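\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Hopenwasser's conjecture on the radical of a CSL algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hopenwasser's conjecture: for every commutative subspace lattice $\cl L$, the Jacobson radical of $\cl A=\Alg\cl L$ is the norm closed linear span of the corners $L\cl AL^\perp$, $L\in\cl L$. More precisely, the distance from $T\in\cl A$ to this span is the largest spectral radius of $XT$, as $X$ runs over the unit ball of $\cl A$. We also show that:\\
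(i) The same holds for every weak* closed algebra containing a masa on a separable Hilbert space, whether or not its lattice is synthetic.\\
(ii) If $\cl L_2$ is the image of $\cl L_1$ under a CSL homomorphism, then the radical of $\Alg\cl L_2$, and the distance to it, can be computed in $\Alg\cl L_1$ through the associated Morita bimodules.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a complex Hilbert space and $B(H)$ the algebra of its bounded operators. Projections are orthogonal, $L^\perp=I-L$, and $r(T)$ is the spectral radius of $T$. With a set $\cl L$ of projections one associates the algebra
$$\Alg\cl L=\{T\in B(H): L^\perp TL=0\ \text{ for all } L\in\cl L\},$$
and with a set $\cl A$ of operators the lattice $\Lat\cl A$ of its invariant projections. A commutative subspace lattice (CSL) is a lattice of commuting projections, containing $0$ and $I$, which is complete or, equivalently, strongly closed. The study of the CSL algebras $\Alg\cl L$ began with Arveson \cite{arv}. They are the reflexive algebras which contain a maximal abelian selfadjoint algebra (masa).

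A guiding problem of the subject is to read the structure of $\Alg\cl L$ from $\cl L$. Eleftherakis \cite{ele1} proved that two CSLs are isomorphic exactly when their algebras are spatially Morita equivalent. In \cite{ele2} he extended this to bilattices and masa bimodules, and used onto homomorphisms to transfer synthesis and the existence of compact operators. Here we consider the Jacobson radical
$$\Rad\cl A=\{T\in\cl A: r(XT)=0\ \text{ for all } X\in\cl A\}.$$

Every $L\in\cl L$ gives an ideal $L\cl AL^\perp$ of $\cl A=\Alg\cl L$ whose square is zero. The norm closed linear span $\cl R$ of these ideals, known as the Ringrose ideal, is therefore contained in $\Rad\cl A$. Ringrose \cite{rin} proved in 1965 that $\cl R=\Rad\cl A$ when $\cl L$ is a nest. Hopenwasser's conjecture, which goes back to \cite{hop} (see also \cite{hl}), asserts this equality for all CSLs. The strongest earlier result known to us is due to Davidson and Orr \cite{do}. They proved the conjecture for lattices of width two, that is, those generated by two commuting nests, and reduced the completely distributive case to a combinatorial problem.

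We prove the conjecture for every CSL. It follows from the formula
\begin{equation}\label{main}
\dist(T,\cl R)=\max\{r(XT): X\in\cl A,\ \|X\|\le1\},\qquad T\in\cl A,
\end{equation}
see Theorem \ref{t:main}. On a separable space the formula is valid in every weak* closed algebra containing a masa. The proof also gives estimates which are uniform over all lattices, including the finite ones, Corollary \ref{c:pave}. In the last section we extend (\ref{main}) to the bimodules which \cite{ele2} attaches to an onto CSL homomorphism. In particular, the radicals of spatially Morita equivalent CSL algebras determine each other.

The main task is to find a unit vector $\xi$ for which $\|L^\perp T\xi\|$ is close to $\|L^\perp\xi\|$ for all $L\in\cl L$ at once, when $T$ is a contraction at distance almost one from $\cl R$. A minimax argument gives such a vector for an ampliation $T\oplus\dots\oplus T$, with no bound on the number of copies. This step is modelled on the theory of the structured singular value, whose convex upper bound becomes exact after ampliation \cite{bft}. In that theory the ampliation cannot be removed, even at the cost of a constant factor \cite{tre}. In our setting it can, by a dimension free inequality for Gaussian quadratic forms on an ordered set, Theorem \ref{t:gauss}. This inequality is the main new ingredient. The remaining tools are an approximate form of the vector interpolation theorem of Lance and Hopenwasser \cite{lan,hop2}, and localization at a character of $C^*(\cl L)$, as in \cite{rin,hop,hl}.

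\medskip

We now fix notation. An \emph{interval} of a CSL $\cl L$ is a projection $LM^\perp=L-LM$ with $L,M\in\cl L$. A product of intervals is an interval. If $E$ is an interval, then $T\mapsto ETE$ is multiplicative on $\Alg\cl L$. An \emph{atom} is a nonzero interval $E$ with $LE\in\{0,E\}$ for all $L\in\cl L$.

The letter $\cl F$ always denotes a finite sublattice of $\cl L$ containing $0$ and $I$. Its atoms $E_x$, $x\in\Lambda$, are the minimal projections of $C^*(\cl F)$. We order $\Lambda$ by writing $y\le x$ if every member of $\cl F$ which dominates $E_x$ also dominates $E_y$. In this case $E_yB(H)E_x\subset\Alg\cl F$. A subset $U$ of an ordered set is an \emph{upper set} if $y\in U$ and $y\le x$ imply $x\in U$. The projections $L^\perp$, $L\in\cl F$, are exactly the sums $\sum_{x\in U}E_x$ over the upper sets $U\subset\Lambda$. For $T\in\Alg\cl L$ put
$$\Delta_{\cl F}(T)=\sum_{x\in\Lambda}E_xTE_x,\qquad N(T)=\inf_{\cl F}\|\Delta_{\cl F}(T)\|.$$
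Each $\Delta_{\cl F}$ is a contractive homomorphism, and $\|\Delta_{\cl F}(T)\|$ decreases as $\cl F$ grows. So $N$ is a submultiplicative seminorm.

\begin{definition}\label{d:adm}
Let $\cl L$ be a CSL on $H$. An algebra $\cl A$ is admissible for $\cl L$ if one of the following holds:

$(i)$ $\cl A=\Alg\cl L$;

$(ii)$ $H$ is separable, $\cl A$ is weak* closed and contains a masa, and $\Lat\cl A=\cl L$.
\end{definition}

In both cases $\cl L\subset\cl A\subset\Alg\cl L$. In case $(ii)$ we take $H=L^2(\Omega,m)$ for a standard probability space, with the masa acting by multiplication. An operator $X$ is \emph{pseudointegral} if $\langle Xf,g\rangle=\int f(t)\overline{g(s)}\,d\pi(s,t)$ for a measure $\pi$ such that both marginals of $|\pi|$ are at most a multiple of $m$. The following result is needed only for case $(ii)$.

\begin{theorem}[\cite{arv}; see also {\cite[Chapter 22]{dav}}]\label{t:arv}
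A weak* closed algebra $\cl A$ on $L^2(\Omega,m)$ containing the multiplication masa contains every pseudointegral operator in $\Alg\Lat\cl A$.
\end{theorem}

\section{Ordered sets and Gaussian quadratic forms}

In this section $\Lambda$ is a finite partially ordered set. We start with a standard form of the monotone coupling theorem \cite{str}.

\begin{lemma}\label{l:flow}
Let $\alpha,\beta$ be finite positive measures on $\Lambda$ and let $\varepsilon\ge0$. Suppose that $\beta(U)\le\alpha(U)+\varepsilon$ for every upper set $U$. Then there is a positive measure $\pi$ on $\{(x,y):y\le x\}$, of mass at least $\beta(\Lambda)-\varepsilon$, whose first marginal is at most $\alpha$ and whose second marginal is at most $\beta$.
\end{lemma}

\begin{proof}
Take two copies of $\Lambda$. Join a source to each $x$ in the first copy with capacity $\alpha(x)$. Join $x$ to each $y\le x$ in the second copy with infinite capacity, and join $y$ to a sink with capacity $\beta(y)$. Given a cut of finite capacity, let $S$ be the part of the second copy on the side of the sink, and $U$ the upper set generated by $S$. The capacity of the cut is at least
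$$\beta(\Lambda\setminus S)+\alpha(U)\ge\beta(\Lambda)-\varepsilon.$$
Now apply the max-flow min-cut theorem.
\end{proof}

Let $\gamma$ be the standard Gaussian measure on $\bb R^p$. We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$, $\|\cdot\|_2$ for the operator and Hilbert--Schmidt norms of a matrix. We recall some standard facts; see \cite{jan}. For real symmetric matrices $M,A$,
\begin{equation}\label{wick}
\int\big(\langle Mz,z\rangle-\tr M\big)\langle Az,z\rangle\,d\gamma(z)=2\tr(MA).
\end{equation}
Every real $F\in L^2(\gamma)$ has an orthogonal Hermite expansion $F=\sum_{k\ge0}F^{(k)}$. If $F$ is even, the terms of odd degree vanish. With $W(F)=\int F(z)(zz^{\mathsf T}-I)\,d\gamma(z)$ we have
\begin{equation}\label{second}
F^{(2)}(z)=\tfrac12\big(\langle W(F)z,z\rangle-\tr W(F)\big),\qquad
\|W(F)\|_2^2=2\|F^{(2)}\|^2_{L^2(\gamma)}.
\end{equation}
Also $\int|\nabla F|^2d\gamma=\sum_kk\|F^{(k)}\|_{L^2(\gamma)}^2$ whenever the sum is finite. Finally, for $0<t<1$ the Ornstein--Uhlenbeck operator
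$$O_tF(z)=\int F\big(tz+\sqrt{1-t^2}\,z'\big)\,d\gamma(z')$$
multiplies $F^{(k)}$ by $t^k$.

\begin{lemma}\label{l:ou}
Let $F:\bb R^p\to\{0,1\}$ be an even Borel function and $0<t\le1/2$. Then

$(i)$ $\|O_tF-\int F\,d\gamma\|_{L^2(\gamma)}\le t^2$;

$(ii)$ $\big(\int|\nabla O_tF(z)-t^2W(F)z|^2\,d\gamma(z)\big)^{1/2}\le2t^4$;

$(iii)$ $|\nabla O_tF(z)|\le2t\,(O_tF(z))^{3/4}$ for every $z$.
\end{lemma}

\begin{proof}
Parts $(i)$ and $(ii)$ follow from the Hermite expansion, since $\nabla F^{(2)}(z)=W(F)z$ and $kt^{2k}\le4t^8$ for $k\ge4$. For a unit vector $e$, differentiation of the Gaussian kernel gives
$$\langle\nabla O_tF(z),e\rangle=\frac t{\sqrt{1-t^2}}\int F\big(tz+\sqrt{1-t^2}\,z'\big)\langle z',e\rangle\,d\gamma(z').$$
By H\"older's inequality with exponents $4/3$ and $4$, the integral has modulus at most $3^{1/4}(O_tF(z))^{3/4}$. This gives $(iii)$.
\end{proof}

The next theorem moves a maximum over upper sets inside a Gaussian integral. It is essential that the bound depends neither on $p$ nor on $\Lambda$.

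\begin{theorem}\label{t:gauss}
Let $A_x,B_x$, $x\in\Lambda$, be real positive semidefinite $p\times p$ matrices with $\sum_x\tr A_x=1$, and let $\delta>0$. Suppose that for every upper set $U$ the matrix
$$C_U=\sum_{x\in U}(A_x-B_x)$$
is positive semidefinite and has trace at most $\delta$. Then
$$\int\max_U\,\langle C_Uz,z\rangle\,d\gamma(z)\le K_0\,\delta^{1/16},$$
where $K_0$ is an absolute constant.
\end{theorem}

\begin{proof}
Call the integral $J$. Since $J\le\sum_x\tr A_x=1$, we may assume $\delta\le1/4$. The symbol $\lesssim$ denotes an inequality up to an absolute constant.

Adjoin to $\Lambda$ a new least element $o$, with $A_o=0$ and $B_o=C_\Lambda$. The only new upper set is the whole set, and its matrix is zero. So we may also assume that $\sum_xA_x=\sum_xB_x$.

\smallskip
\emph{Step 1: a coupling.} For each $z\in\bb R^p$, the measures $\alpha_z(x)=\langle A_xz,z\rangle$ and $\beta_z(x)=\langle B_xz,z\rangle$ have equal mass, and $\beta_z(U)\le\alpha_z(U)$ on upper sets. By Lemma \ref{l:flow} they are the marginals of a positive measure $\pi_z$ on $\{(x,y):y\le x\}$. The sets of such measures are compact, and form a multifunction of $z$ with closed graph. So we can choose $z\mapsto\pi_z$ Borel.

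Let $(\omega,\bx,\by)$ be a random triple whose law is the probability measure $\pi_z(x,y)\,d\gamma(z)$, and let $\bb E$ denote expectation. Then $\by\le\bx$ almost surely. Put $\hat A_x=A_x/\tr A_x$ and $\hat B_y=B_y/\tr B_y$ when the traces are nonzero. Given $\bx=x$, the vector $\omega$ has density $\langle\hat A_xz,z\rangle$ with respect to $\gamma$. Given $\by=y$, it has density $\langle\hat B_yz,z\rangle$. These densities are convex combinations of functions $\langle z,e\rangle^2$ with $|e|=1$, so their norms in $L^2(\gamma)$ are at most $\sqrt3$. Hence, for any Borel functions $f_x$, $x\in\Lambda$,
\begin{equation}\label{dens}
\max\big\{\bb E|f_{\bx}(\omega)|,\ \bb E|f_{\by}(\omega)|\big\}\le\sqrt3\,\max_x\|f_x\|_{L^2(\gamma)}.
\end{equation}
We have no such control of the law of $\omega$ given the pair $(\bx,\by)$, and none will be used.

Enumerate the upper sets, and let $U(z)$ be the first one which maximizes $\langle C_Uz,z\rangle$. Let $F_x$ be the indicator function of $\{z:x\in U(z)\}$. These functions are even and Borel, and $F_y\le F_x$ when $y\le x$. Thus the random function $D=F_{\bx}-F_{\by}$ takes only the values $0$ and $1$. We have
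$$J=\bb E\,D(\omega),\qquad J_0:=\bb E\int D\,d\gamma=\int\tr C_{U(z)}\,d\gamma(z)\le\delta.$$
Put $W_x=W(F_x)$. Applying (\ref{second}) to $F_x$ and to $D$, we get
\begin{equation}\label{hs}
\|W_x\|_2^2\le2,\qquad\bb E\|W_{\bx}-W_{\by}\|_2^2\le2\delta.
\end{equation}
For a matrix $A$ of trace one, $\int F_x(z)\langle Az,z\rangle\,d\gamma=\int F_x\,d\gamma+\tr(W_xA)$. Therefore
\begin{equation}\label{flux}
J=J_0+\bb E\tr(W_{\bx}\hat A_{\bx})-\bb E\tr(W_{\by}\hat B_{\by}).
\end{equation}

\smallskip
\emph{Step 2: the vectors $u=W_{\bx}\omega$ and $v=W_{\by}\omega$ are close.} Take $t=\sqrt\delta$. Lemma \ref{l:ou}$(i)$ and (\ref{dens}), applied to $F_{\bx}$ and $F_{\by}$ separately, give
$$\bb E\,O_tD(\omega)\le J_0+2\sqrt3\,t^2\le5\delta.$$
Lemma \ref{l:ou}$(iii)$ holds at every point, so it applies to the random function $D$ at the random point $\omega$. With Jensen's inequality it yields
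$$\bb E|\nabla O_tD(\omega)|\le2t(5\delta)^{3/4}.$$
On the other hand Lemma \ref{l:ou}$(ii)$ and (\ref{dens}), again applied to $F_{\bx}$ and $F_{\by}$ separately, give
$$\bb E\,|\nabla O_tD(\omega)-t^2(u-v)|\le4\sqrt3\,t^4.$$
Combining the last two inequalities and dividing by $t^2$, we obtain $\bb E|u-v|\lesssim\delta^{1/4}$.

By diagonalization and the triangle inequality, the function $|W_xz|^2$ has norm in $L^4(\gamma)$ at most $\|W_x\|_2^2\,\|z_1^2\|_{L^4(\gamma)}$. So (\ref{dens}) and (\ref{hs}) give $\bb E|u|^4+\bb E|v|^4\lesssim1$. It follows that
\begin{equation}\label{uv}
\bb E\big[|u-v|(|u|+|v|)\big]\le\big(\bb E|u-v|\big)^{1/2}\big(\bb E(|u|+|v|)^3\big)^{1/2}\lesssim\delta^{1/8}.
\end{equation}

\smallskip
\emph{Step 3: comparison of the traces in (\ref{flux}).} For $0<s\le1$ put
$$R_x=W_x(W_x^2+s^2)^{-1}=\tfrac12\big((W_x+is)^{-1}+(W_x-is)^{-1}\big),\qquad M_x=W_xR_xW_x.$$
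The spectral theorem and the resolvent identity give
$$\|M_x-W_x\|\le s/2,\qquad\|R_x\|\le s^{-1},\qquad\|R_x-R_y\|\le s^{-2}\|W_x-W_y\|.$$
Define the random variables
$$Z=\langle R_{\bx}u,u\rangle-\tr M_{\bx},\qquad Z'=\langle R_{\by}v,v\rangle-\tr M_{\by}.$$
Since $\langle R_{\bx}u,u\rangle=\langle M_{\bx}\omega,\omega\rangle$, conditioning on $\bx$ and using (\ref{wick}) shows that $\bb EZ=2\,\bb E\tr(M_{\bx}\hat A_{\bx})$. In the same way $\bb EZ'=2\,\bb E\tr(M_{\by}\hat B_{\by})$. Thus (\ref{flux}) implies
$$J\le\delta+s+\tfrac12\,\bb E|Z-Z'|.$$
Now
\begin{align*}
|\langle R_{\bx}u,u\rangle-\langle R_{\by}v,v\rangle|&\le s^{-2}\|W_{\bx}-W_{\by}\|_2\,|u|^2+s^{-1}|u-v|(|u|+|v|),\\
|\tr M_{\bx}-\tr M_{\by}|&\le\big(2s^{-2}+2\sqrt2\,s^{-1}\big)\|W_{\bx}-W_{\by}\|_2.
\end{align*}
By (\ref{hs}), (\ref{uv}) and the bound on $\bb E|u|^4$, we conclude that
$$J\lesssim s+s^{-1}\delta^{1/8}+s^{-2}\delta^{1/2}.$$
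The choice $s=\delta^{1/16}$ finishes the proof.
\end{proof}

\section{Vector states and interpolation}

In this section and the next, $\cl L$ is a CSL on $H$ and $\cl A$ is admissible for $\cl L$. We compare vectors by means of the pseudometric
$$d(\xi,\eta)=\sup_{L\in\cl L}\big|\,\|L^\perp\xi\|^2-\|L^\perp\eta\|^2\big|.$$
An interval is a difference of two projections of the form $L^\perp$. Hence
\begin{equation}\label{int}
\big|\,\|E\xi\|^2-\|E\eta\|^2\big|\le2d(\xi,\eta)\quad\text{for every interval } E.
\end{equation}

Let $\cl C$ be the weak* closed convex hull of $\{L^\perp:L\in\cl L\}$. The following fact goes back to \cite{arv}; we include a proof.

\begin{lemma}\label{l:hull}
If $w\in\cl C$ and $0\le s\le1$, then the spectral projection $1_{[0,s]}(w)$ belongs to $\cl L$. In particular, $\cl C\subset C^*(\cl L)$.
\end{lemma}

\begin{proof}
The convex hull of $\{L^\perp:L\in\cl F\}$ consists of the operators $\sum_xf(x)E_x$ with $f:\Lambda\to[0,1]$ nondecreasing. So it is stable under $w\mapsto g(w)$ for every continuous nondecreasing $g:[0,1]\to[0,1]$. The set $\cl C$ is the strong closure of the union of these hulls, so it has the same property. Taking a monotone limit, we find that $Q=1_{(s,1]}(w)\in\cl C$.

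Being a projection, $Q$ is an extreme point of $\cl C$. By Milman's theorem it is a weak* limit of projections $L^\perp$. A net of projections which converges weakly to a projection converges strongly, and so $Q^\perp\in\cl L$.
\end{proof}

We use the minimax theorem in the following form \cite{fan}. Let $f(\rho,w)$ be a real function on a product of two convex sets, affine in each variable. If the second set is compact and $f$ is continuous in $w$, then $\inf_\rho\max_wf=\max_w\inf_\rho f$.

\begin{theorem}\label{t:vector}
Let $T\in\Alg\cl L$ be a contraction and $n\in\bb N$. Suppose that $\|\Delta_{\cl F}(T)\|^2>1-1/n$ for every chain $\cl F\subset\cl L$ with at most $n$ atoms. Then there is a unit vector $\xi\in H$ with
$$d(\xi,T\xi)\le Kn^{-1/16},$$
where $K$ is an absolute constant.
\end{theorem}

\begin{proof}
Let $w\in\cl C$. By Lemma \ref{l:hull}, the projections $L_0=0$ and $L_j=1_{[0,j/n]}(w)$, $1\le j\le n$, form a chain in $\cl L$. So for some $E=L_j-L_{j-1}$ there is a unit vector $\zeta\in EH$ with $\|ET\zeta\|^2>1-1/n$. Then
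$$\langle(w-T^*wT)\zeta,\zeta\rangle\le\frac jn-\frac{j-1}n\Big(1-\frac1n\Big)\le\frac2n.$$
Apply the minimax theorem to $\tr\big(\rho(w-T^*wT)\big)$, where $w\in\cl C$ and $\rho$ runs over the positive finite rank operators of trace one. We obtain vectors $\xi_1,\dots,\xi_p$ with $\sum_j\|\xi_j\|^2=1$ and
\begin{equation}\label{mixed}
\sum_{j=1}^p\big(\|L^\perp\xi_j\|^2-\|L^\perp T\xi_j\|^2\big)\le\delta:=3/n\qquad\text{for all } L\in\cl L.
\end{equation}

For $z\in\bb R^p$ put
$$\xi(z)=\sum_jz_j\xi_j,\qquad q_L(z)=\|L^\perp\xi(z)\|^2-\|L^\perp T\xi(z)\|^2.$$
Since $L^\perp T=L^\perp TL^\perp$ and $\|T\|\le1$, the quadratic form $q_L$ is nonnegative. By (\ref{mixed}) its trace is at most $\delta$. Given $\cl F$, define real symmetric matrices $A_x,B_x$ by
$$\langle A_xz,z\rangle=\|E_x\xi(z)\|^2,\qquad\langle B_xz,z\rangle=\|E_xT\xi(z)\|^2.$$
They satisfy the hypotheses of Theorem \ref{t:gauss}, and the forms $\langle C_Uz,z\rangle$ are the forms $q_L$, $L\in\cl F$. Thus $\int\max_{L\in\cl F}q_L\,d\gamma\le K_0\delta^{1/16}$.

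The set $\{q_L:L\in\cl L\}$ lies in a finite dimensional space, so it has a countable dense subset. Finite subsets of $\cl L$ generate finite sublattices. Hence monotone convergence gives
$$\int\sup_{L\in\cl L}q_L(z)\,d\gamma(z)\le K_0\delta^{1/16}=K_0\delta^{1/16}\int\|\xi(z)\|^2\,d\gamma(z).$$
So $\sup_Lq_L(z)\le K_0\delta^{1/16}\|\xi(z)\|^2$ for some $z$ with $\xi(z)\ne0$. Take $\xi=\xi(z)/\|\xi(z)\|$.
\end{proof}

Our next aim is to send $T\xi$ back near $\xi$ by a contraction in $\cl A$.

\begin{lemma}\label{l:pos}
$(i)$ In case $(ii)$ of Definition \ref{d:adm}, every $X\in\Alg\cl L$ which maps nonnegative functions to nonnegative functions belongs to $\cl A$.

$(ii)$ In both cases, $EB(H)E\subset\cl A$ for every atom $E$ of $\cl L$.
\end{lemma}

\begin{proof}
$(i)$ Let $Q_n$ be multiplication by the indicator of the set where $X1\le n$ and $X^*1\le n$. Since $\Omega$ is standard, the positive bimeasure $(\sigma,\tau)\mapsto\langle Q_nXQ_n1_\tau,1_\sigma\rangle$ extends to a measure on $\Omega\times\Omega$. Its marginals are at most $nm$. So $Q_nXQ_n$ is a pseudointegral operator in $\Alg\cl L$, and belongs to $\cl A$ by Theorem \ref{t:arv}. Now let $n\to\infty$.

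$(ii)$ Clearly $EB(H)E\subset\Alg\cl L$. On $L^2(\Omega,m)$ this space is the weak* closed span of its rank one operators with nonnegative kernel, so $(i)$ applies.
\end{proof}

The next lemma is an approximate version of the interpolation theorem of \cite{lan,hop2}.

\begin{lemma}\label{l:interp}
If $\xi,\eta\in H$ and $\|\xi\|=1$, there is a contraction $X\in\cl A$ with $\langle X\eta,\xi\rangle\ge1-d(\xi,\eta)$.
\end{lemma}

\begin{proof}
Given $\cl F$, apply Lemma \ref{l:flow} with $\alpha(x)=\|E_x\eta\|^2$, $\beta(y)=\|E_y\xi\|^2$ and $\varepsilon=d(\xi,\eta)$. Define $X_{\cl F}\in\Alg\cl F$ by
$$X_{\cl F}\zeta=\sum_{\pi(x,y)>0}\frac{\pi(x,y)}{\alpha(x)\beta(y)}\,\langle\zeta,E_x\eta\rangle\,E_y\xi.$$
Then $\langle X_{\cl F}\eta,\xi\rangle$ is the mass of $\pi$, which is at least $1-\varepsilon$. By the Cauchy--Schwarz inequality and the bounds on the marginals,
$$|\langle X_{\cl F}\zeta,\zeta'\rangle|\le\sum_{\pi(x,y)>0}\pi(x,y)\frac{\|E_x\zeta\|}{\sqrt{\alpha(x)}}\frac{\|E_y\zeta'\|}{\sqrt{\beta(y)}}\le\|\zeta\|\,\|\zeta'\|.$$
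A weak* cluster point $X$ of the net $(X_{\cl F})$ is a contraction in $\Alg\cl L$ with $\langle X\eta,\xi\rangle\ge1-\varepsilon$.

In case $(ii)$ of Definition \ref{d:adm}, write $\xi=V_1|\xi|$ and $\eta=V_2|\eta|$ with unitaries $V_1,V_2$ in the masa. Each $V_1^*X_{\cl F}V_2$ has a nonnegative kernel, so $V_1^*XV_2$ preserves nonnegative functions. By Lemma \ref{l:pos}, $X\in\cl A$.
\end{proof}

\begin{lemma}\label{l:glue}
Let $E_1\ge E_2\ge\cdots$ be intervals, and let $\xi_k$ be unit vectors with $\|(E_k-E_{k+1})\xi_k\|\to1$. If $d(\xi_k,\eta_k)\to0$, then there is a contraction $X\in\cl A$, commuting with every $E_k$, such that $\|X\eta_k-\xi_k\|\to0$.
\end{lemma}

\begin{proof}
The projections $G_k=E_k-E_{k+1}$ are mutually orthogonal and lie in $\cl A$. By (\ref{int}), both $\|\eta_k\|$ and $\|G_k\eta_k\|$ tend to $1$. So $G_k^\perp\xi_k\to0$ and $G_k^\perp\eta_k\to0$. Lemma \ref{l:interp} gives contractions $X_k\in\cl A$ with $\langle X_k\eta_k,\xi_k\rangle\to1$. The strongly convergent sum $X=\sum_kG_kX_kG_k$ is a contraction in $\cl A$ which commutes with every $E_k$. Since $G_kXG_k=G_kX_kG_k$, we have $\langle X\eta_k,\xi_k\rangle\to1$. Together with $\|X\eta_k\|\le\|\eta_k\|\to1$, this gives the conclusion.
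\end{proof}

\section{The radical of a CSL algebra}

\begin{lemma}\label{l:local}
Let $T\in\Alg\cl L$ with $N(T)=1$. Then at least one of the following holds.

$(a)$ There is an atom $E$ of $\cl L$ with $\|ETE\|=1$.

$(b)$ There are intervals $E_1\ge E_2\ge\cdots$ and unit vectors $\xi_k$ such that
$$\|(E_k-E_{k+1})\xi_k\|\to1,\qquad d(\xi_k,E_kTE_k\xi_k)\to0.$$
\end{lemma}

\begin{proof}
A character of $C^*(\cl L)$ takes the value $1$ on exactly one atom $E$ of $\cl F$. Let $S_{\cl F}$ be the set of characters for which this atom satisfies $\|ETE\|\ge1$. These sets are compact and nonempty, and decrease as $\cl F$ grows. Choose $\phi$ in their intersection, and let $\cl E$ be the set of intervals $E$ with $\phi(E)=1$. Then $\cl E$ is closed under products. Every nonzero interval is an atom of some $\cl F$, and every $\cl F$ has an atom in $\cl E$. Consequently
\begin{equation}\label{carrier}
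\inf_{E\in\cl E}\|ETE\|=1.
\end{equation}

The decreasing net $\cl E$ converges strongly to $E_\infty=L_0M_0^\perp$, where
$$L_0=\bigwedge\{L\in\cl L:\phi(L)=1\},\qquad M_0=\bigvee\{M\in\cl L:\phi(M)=0\}.$$
Suppose that $E_\infty\ne0$. Then $E_\infty$ is an atom of $\cl L$. Also $L_0\not\le M_0$, which forces $\phi(L_0)=1$ and $\phi(M_0)=0$. So $E_\infty$ is the least member of $\cl E$, and $(a)$ follows from (\ref{carrier}).

Now suppose that $E_\infty=0$. We choose $E_k\in\cl E$ and $\xi_k$ inductively. By (\ref{carrier}) and the strong convergence, we can find $E_k\in\cl E$ such that $c_k=\|E_kTE_k\|$ satisfies $1\ge c_k^{-2}>1-1/k$ and, if $k>1$,
$$E_k\le E_{k-1},\qquad\|E_k\xi_{k-1}\|<1/k.$$
Put $T_k=c_k^{-1}E_kTE_k$. Given $\cl F$, let $E$ be its atom which lies in $\cl E$. Then $EE_k\in\cl E$, so
$$\|\Delta_{\cl F}(T_k)\|\ge\|ET_kE\|\ge c_k^{-1}.$$
By Theorem \ref{t:vector} there is a unit vector $\xi_k$ with $d(\xi_k,T_k\xi_k)\le Kk^{-1/16}$. This completes the induction.

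We have $\|E_k\xi_k\|\ge\|T_k\xi_k\|\to1$, $E_{k+1}\xi_k\to0$ and $c_k\to1$. Hence $(b)$ holds.
\end{proof}

\begin{theorem}\label{t:main}
Let $\cl L$ be a CSL and let $\cl A$ be $\Alg\cl L$, or any other algebra admissible for $\cl L$. Let $\cl R$ be the norm closed linear span of the spaces $L\cl AL^\perp$, $L\in\cl L$. Then for every $T\in\cl A$,
$$\max_{X\in\cl A,\ \|X\|\le1}r(XT)=\dist(T,\Rad\cl A)=\dist(T,\cl R)=N(T).$$
\end{theorem}

\begin{proof}
If $E_x,E_y$ are distinct atoms of $\cl F$, some $L\in\cl F$ dominates one of them and is orthogonal to the other. So $E_xTE_y$ is either zero or in $L\cl AL^\perp$. It follows that $T-\Delta_{\cl F}(T)\in\cl R$. Each $L\cl AL^\perp$ is an ideal with square zero, so $\cl R\subset\Rad\cl A$. Passing to the quotient by the radical does not change the spectrum. Therefore, for every contraction $X\in\cl A$,
$$r(XT)\le\dist(T,\Rad\cl A)\le\dist(T,\cl R)\le N(T).$$
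It remains to find, when $N(T)=1$, a contraction $X\in\cl A$ with $r(XT)\ge1$. We use Lemma \ref{l:local}.

In case $(a)$ take $X=ET^*E$, which lies in $\cl A$ by Lemma \ref{l:pos}. Compression to $E$ is multiplicative, so
$$r(XT)\ge r(EXTE)=\|ETE\|^2=1.$$

In case $(b)$ apply Lemma \ref{l:glue} with $\eta_k=E_kTE_k\xi_k$. The resulting contraction $X$ commutes with $E_k$, and hence
$$E_kXTE_k\xi_k-\xi_k=X\eta_k-\xi_k\to0.$$
The operators $E_kXTE_k$ are uniformly bounded. So for each fixed $j$, as $k\to\infty$,
\begin{equation}\label{powers}
\|(XT)^j\|\ge\|E_k(XT)^jE_k\xi_k\|=\|(E_kXTE_k)^j\xi_k\|\to1.
\end{equation}
Thus $r(XT)\ge1$.
\end{proof}

\begin{corollary}[Hopenwasser's conjecture]\label{c:hop}
Let $\cl L$ be any CSL and $\cl A=\Alg\cl L$. For $T\in\cl A$ the following are equivalent.

$(i)$ $T\in\Rad\cl A$.

$(ii)$ For every $\varepsilon>0$, the identity is a finite sum of mutually orthogonal intervals $E$ of $\cl L$ with $\|ETE\|<\varepsilon$.

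$(iii)$ $T$ belongs to the Ringrose ideal $\cl R$.

$(iv)$ $T$ belongs to the norm closure of the union of the nilpotent ideals of $\cl A$.

\noindent The same is true of every admissible algebra $\cl A$. In particular, $\Rad\cl A=\cl A\cap\Rad(\Alg\cl L)$.
\end{corollary}

\begin{proof}
Condition $(ii)$ says that $N(T)=0$, so $(i)$--$(iii)$ are equivalent by Theorem \ref{t:main}. A finite sum of nilpotent ideals is nilpotent, and nilpotent ideals lie in the radical. This gives $(iii)\Rightarrow(iv)\Rightarrow(i)$. The last assertion holds because $(ii)$ does not involve $\cl A$.
\end{proof}

The number of intervals in $(ii)$ can be bounded independently of the lattice.

\begin{corollary}\label{c:pave}
For every $j\in\bb N$ and $0<a<b$ there is an integer $q$ with the following property. Let $\cl L$ be a CSL and $T\in\Alg\cl L$ a contraction such that $\|(XT)^j\|\le a^j$ for all contractions $X\in\Alg\cl L$. Then $\|\Delta_{\cl F}(T)\|\le b$ for some chain $\cl F\subset\cl L$ with at most $q$ atoms.
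\end{corollary}

\begin{proof}
Choose $n$ so large that $\varepsilon=(2Kn^{-1/16})^{1/2}$ satisfies $1-(j+1)\varepsilon>(a/b)^j$. Let $E=L-M$, where $M\le L$, be an interval with $c=\|ETE\|>b$. Put $S=c^{-1}ETE$.

Suppose that $S$ satisfies the hypothesis of Theorem \ref{t:vector}. That theorem and Lemma \ref{l:interp} give a unit vector $\xi$ and a contraction $X\in\Alg\cl L$ with $\|XS\xi-\xi\|\le\varepsilon$. In particular $\|E\xi\|\ge\|XS\xi\|\ge1-\varepsilon$. Since $E(XS)^j=c^{-j}E(XT)^jE$, we reach the contradiction
$$(a/b)^j\ge\|E(XS)^j\xi\|\ge1-(j+1)\varepsilon.$$

So there is a chain $\cl F'$ with at most $n$ atoms and $\|\Delta_{\cl F'}(ETE)\|\le(1-1/n)^{1/2}c$. The projections $M+EL'$, $L'\in\cl F'$, form a chain in $\cl L$ from $M$ to $L$. It divides $E$ into at most $n$ intervals, on each of which the compression of $T$ has norm at most $(1-1/n)^{1/2}c$. Start with the chain $\{0,I\}$, and in each round divide every atom on which the norm exceeds $b$. If $(1-1/n)^{l/2}\le b$, then $l$ rounds suffice, and we take $q=n^l$.
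\end{proof}

\section{CSL homomorphisms and Morita equivalence}

Let $\cl L_1,\cl L_2$ be CSLs on $H_1,H_2$, and put $\cl A_i=\Alg\cl L_i$. Let $\theta:\cl L_1\to\cl L_2$ be an onto CSL homomorphism, that is, a surjection preserving arbitrary suprema and infima. As in \cite{ele2}, consider the bimodules
\begin{align*}
\cl U&=\{U\in B(H_1,H_2):\theta(L)^\perp UL=0\ \text{ for all } L\in\cl L_1\},\\
\cl V&=\{V\in B(H_2,H_1):L^\perp V\theta(L)=0\ \text{ for all } L\in\cl L_1\}.
\end{align*}
Then $\cl N=\{L\oplus\theta(L):L\in\cl L_1\}$ is a CSL, and
$$\Alg\cl N=\begin{pmatrix}\cl A_1&\cl V\\ \cl U&\cl A_2\end{pmatrix}.$$
By \cite[Section 4]{ele2}, the products $UV$ span a weak* dense subspace of $\cl A_2$. This alone does not recover one radical from the other, since radicals need not be weak* closed. We use instead the vectors of Lemma \ref{l:local}, which can be moved into $H_1$. Below, $d$, $N$ and $\cl C$ refer to $\cl N$.

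\begin{lemma}\label{l:move}
For every unit vector $\xi\in H_1\oplus H_2$ and $\varepsilon>0$, there is a unit vector $\zeta\in H_1$ with $d(\zeta,\xi)\le\varepsilon$.
\end{lemma}

\begin{proof}
An interval of $\cl N$ which vanishes on $H_1$ is zero. So restriction to $H_1$ is injective on $C^*(\cl F)$ for each finite sublattice $\cl F\subset\cl N$, and hence isometric on $C^*(\cl N)$. By Lemma \ref{l:hull} it preserves the spectrum of every $h\in\cl C-\cl C$. Thus
$$\inf_\rho\big(\tr(\rho\,h|_{H_1})-\langle h\xi,\xi\rangle\big)\le0,$$
where $\rho$ runs over the positive operators of trace one on $H_1$. The minimax theorem gives one $\rho$ for which this difference is at most $\varepsilon$ for all $h\in\cl C-\cl C$. In particular this holds for $h=\pm L^\perp$, $L\in\cl N$. Finally, every normal state of the abelian von Neumann algebra $\cl L_1''$ is a vector state, so $\rho$ can be replaced by a unit vector.
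\end{proof}

\begin{theorem}\label{t:morita}
For every $T\in\cl A_2$,
$$\dist(T,\Rad\cl A_2)=\sup\dist(VTU,\Rad\cl A_1)=\sup r(VTU),$$
where the suprema are over all contractions $U\in\cl U$ and $V\in\cl V$. In particular,
$$\Rad\cl A_2=\{T\in\cl A_2:\cl VT\cl U\subset\Rad\cl A_1\}.$$
\end{theorem}

\begin{proof}
Since $\theta$ is onto, $N$ restricts on each corner $\cl A_i$ to the seminorm defined by $\cl L_i$. By Theorem \ref{t:main} this is the distance to $\Rad\cl A_i$. As $N$ is submultiplicative and bounded by the norm,
$$r(VTU)\le\dist(VTU,\Rad\cl A_1)\le\dist(T,\Rad\cl A_2).$$
For the reverse inequality put $\tilde T=0\oplus T$, assume that $N(\tilde T)=1$, and apply Lemma \ref{l:local} to $\tilde T$.

In case $(a)$ there is an atom $E'\oplus E''$ of $\cl N$ with $\|E''TE''\|=1$, and necessarily $E'\ne0$. For unit vectors $\zeta\in E'H_1$ and $\xi,\eta\in E''H_2$, the rank one operators $U=\langle\cdot,\zeta\rangle\xi$ and $V=\langle\cdot,\eta\rangle\zeta$ belong to $\cl U$ and $\cl V$. We have $r(VTU)=|\langle T\xi,\eta\rangle|$, which can be taken arbitrarily close to $1$.

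In case $(b)$ put $\eta_k=E_k\tilde TE_k\xi_k$. By Lemma \ref{l:move} there are unit vectors $\zeta_k\in H_1$ with $d(\zeta_k,\xi_k)\to0$. Then $d(\zeta_k,\eta_k)\to0$, and $\|(E_k-E_{k+1})\zeta_k\|\to1$ by (\ref{int}). Two applications of Lemma \ref{l:glue} give contractions $X,Y\in\Alg\cl N$, commuting with every $E_k$, such that
$$Y\zeta_k-\xi_k\to0,\qquad X\eta_k-\zeta_k\to0.$$
Let $Q$ be the projection onto $H_1$ and $S=QX\tilde TYQ$. Then $S=VTU\oplus0$, where $V\in\cl V$ and $U\in\cl U$ are corners of $X$ and $Y$. Moreover,
$$E_kSE_k\zeta_k-\zeta_k=QXE_k\tilde TE_kY\zeta_k-\zeta_k\to0.$$
As in (\ref{powers}), we conclude that $r(VTU)=r(S)\ge1$.
\end{proof}

Spatially Morita equivalent CSL algebras have isomorphic lattices \cite{ele1}. For them Theorem \ref{t:morita} applies to both $\theta$ and $\theta^{-1}$, so we also have
$$\Rad\cl A_1=\{T\in\cl A_1:\cl UT\cl V\subset\Rad\cl A_2\}.$$

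\begin{thebibliography}{99}

\bibitem{arv} W. B. Arveson, \emph{Operator algebras and invariant subspaces}, Ann. of Math. (2) 100 (1974), 433--532.

\bibitem{bft} H. Bercovici, C. Foias and A. Tannenbaum, \emph{The structured singular value for linear input/output operators}, SIAM J. Control Optim. 34 (1996), 1392--1404.

\bibitem{dav} K. R. Davidson, \emph{Nest Algebras}, Pitman Research Notes in Mathematics 191, Longman, 1988.

\bibitem{do} K. R. Davidson and J. L. Orr, \emph{The Jacobson radical of a CSL algebra}, Trans. Amer. Math. Soc. 344 (1994), 925--947.

\bibitem{ele1} G. K. Eleftherakis, \emph{TRO equivalent algebras}, Houston J. Math. 38 (2012), 153--175.

\bibitem{ele2} G. K. Eleftherakis, \emph{Bilattices and Morita equivalence of masa bimodules}, arXiv preprint, October 2014.

\bibitem{fan} K. Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. U.S.A. 39 (1953), 42--47.

\bibitem{hop} A. Hopenwasser, \emph{The radical of a reflexive operator algebra}, Pacific J. Math. 65 (1976), 375--392.

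\bibitem{hop2} A. Hopenwasser, \emph{The equation $Tx=y$ in a reflexive operator algebra}, Indiana Univ. Math. J. 29 (1980), 121--126.

\bibitem{hl} A. Hopenwasser and D. R. Larson, \emph{The carrier space of a reflexive operator algebra}, Pacific J. Math. 81 (1979), 417--434.

\bibitem{jan} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge Tracts in Mathematics 129, Cambridge University Press, 1997.

\bibitem{lan} E. C. Lance, \emph{Some properties of nest algebras}, Proc. London Math. Soc. (3) 19 (1969), 45--68.

\bibitem{rin} J. R. Ringrose, \emph{On some algebras of operators}, Proc. London Math. Soc. (3) 15 (1965), 61--83.

\bibitem{str} V. Strassen, \emph{The existence of probability measures with given marginals}, Ann. Math. Statist. 36 (1965), 423--439.

\bibitem{tre} S. Treil, \emph{The gap between complex structured singular value $\mu$ and its upper bound is infinite}, preprint.

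\end{thebibliography}

\end{document}
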